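\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\ID}{\mathbb{D}}
\newcommand{\ml}{\mathcal}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\Db}{\mathfrak{Db}}
\newcommand{\cadre}[1]{\par\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}#1\end{minipage}}\par\medskip}

\begin{document}

\title{Pollicott--Ruelle resonant states and perverse sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a class of algebraic Morse--Smale gradient flows which contains those of flag manifolds, we prove that the Pollicott--Ruelle resonant states of all the resonances are the global sections of a single regular holonomic $\ml{D}$-module. The corresponding perverse sheaf has a purely topological definition, and its monodromy gives the Jordan blocks of the resonances. On complete flag manifolds, we deduce an expression for these blocks in terms of the intersection cohomology of Schubert varieties. We also settle the formula for the Jordan blocks predicted by Frenkel, Losev and Nekrasov. On flag manifolds it holds after passing to an associated graded space, but the formula itself is false for the Grassmannian of planes in $\IC^4$.
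\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be the gradient of a Morse function on a closed oriented manifold $M$. There are two classical ways to read the topology of $M$ from $V$. One may cut $M$ into unstable manifolds, as Thom and Smale did, and regard these as currents~\cite{HL01}. One may also follow Witten~\cite{Wi82} and count the small eigenvalues of a deformed Laplacian. Dang and Rivi\`ere joined the two approaches by constructing a discrete spectrum for the Lie derivative $\ml{L}_V$ of a Morse--Smale flow, its Pollicott--Ruelle spectrum~\cite{DR19,DR20a,DR20b}. In~\cite{DR20c}, they showed that the resonant states at $0$ compute the de Rham cohomology and that, for nonsingular flows, the resonances on the imaginary axis give the Reidemeister torsion. They suggested that the topological content of the spectrum lies in this first band.

Does the rest of the spectrum carry any topology? For a linearizable gradient flow, the resonances and their multiplicities are determined by the Lyapunov exponents at the critical points~\cite{DR19,DR20b}. The only invariant of $\ml{L}_V$ that can contain more is therefore its Jordan structure, which produces the powers of $t$ in the correlation functions. This structure is left undetermined in~\cite{DR20b}, where resonant states are extended from a neighbourhood of a critical point by an abstract spectral projector.

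Jordan blocks do occur. Frenkel, Losev and Nekrasov found them on the Riemann sphere in their work on instantonic quantum mechanics~\cite{FLN07,FLN11}, which was one of the motivations for~\cite{DR20b}. For holomorphic gradient flows on K\"ahler manifolds, they predicted that the space of states factorizes into holomorphic and antiholomorphic parts, and they proposed a formula for the nilpotent part of $\ml{L}_V$. Their treatment of sigma models as logarithmic field theories is modelled on this formula.

In this article, we determine all the resonant states, together with their Jordan structure, for algebraic flows satisfying a Whitney condition. The answer is topological for every resonance, but it involves the complexified unstable manifolds and their singularities. It also allows us to say which part of the prediction of Frenkel, Losev and Nekrasov is correct. Our method needs the algebraic structure, and we obtain nothing for general smooth Morse--Smale flows or for Anosov flows.

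\section{Statement of the main results}\label{s:results}

\subsection{Dynamical framework}

Let $X$ be a smooth connected complex projective variety of dimension $n$ with an algebraic action of $\IC^*$. We suppose that $X$ and the action are defined over $\IR$, and that the real locus $M=X(\IR)$ is nonempty and oriented. We study the flow $\varphi^t(x)=e^t\cdot x$ on $M$. Its generator, and the holomorphic extension of this generator to $X$, are both denoted by $V$. For a fixed point $a\in M$, set
$$X_a=\Big\{x\in X:\ \lim_{\tau\to0}\tau\cdot x=a\Big\},\qquad n_a=\dim_\IC X_a .$$
The unstable manifold of $a$ is $W^u(a)=X_a\cap M$. We always make the following assumption.
\begin{itemize}
\item[(W)] The flow has finitely many fixed points on $M$, and their cells $X_a$ are among the strata of a Whitney stratification of $X$ by invariant subvarieties isomorphic to affine spaces.
\end{itemize}
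As we check in section~\ref{s:spectral}, $\varphi^t$ is then a linearizable Morse--Smale gradient flow. There are two main families of examples.

The first consists of the orientable real flag manifolds, with the flow of a regular cocharacter of a maximal split torus~\cite{DKV83}. The strata are then the orbits of a complex Borel subgroup. The resonances of these flows were recently studied by Morescalchi~\cite{Mo26}.

The second is the \emph{holomorphic case}. Here $M=Y$ is a complex projective manifold with a $\IC^*$-action whose fixed points are isolated and whose unstable manifolds $Y_a$ form a Whitney stratification. One takes $X=Y\times\overline Y$, with $M$ as the diagonal, the action $\tau\cdot(y,y')=(\tau y,\bar\tau y')$ and the strata $Y_a\times\overline{Y}_b$. The bar denotes the conjugate complex structure. Complex flag manifolds are of this type. We stress that (W) is a real restriction, since unstable manifolds of $\IC^*$-actions often fail to form a stratification~\cite{GL26}.

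\subsection{Pollicott--Ruelle resonances}

For $\psi_1\in\Omega^{n-k}(M)$ and $\psi_2\in\Omega^k(M)$, the correlation function is
$$C_{\psi_1,\psi_2}(t)=\int_M\psi_1\wedge\varphi^{-t*}\psi_2 .$$
By~\cite{DR19,DR20a}, its Laplace transform extends meromorphically to $\IC$. The polar part at $z_0$ is the finite sum
\begin{equation}\label{e:polar}
\sum_{l\geq0}\frac{(-1)^l}{(z-z_0)^{l+1}}\int_M\psi_1\wedge(\ml{L}_V+z_0)^l\pi_{z_0}\psi_2 ,
\end{equation}
where $\pi_{z_0}$ is an operator of finite rank from forms to currents. Its range $C^k(z_0)$ is the space of \emph{resonant states} of degree $k$ at $z_0$. We put
$$\ml{R}^k=\bigoplus_{z_0}C^k(z_0),\qquad \ml{N}=\ml{L}_V+z_0\ \text{ on }C^k(z_0).$$
Our aim is to describe $\ml{R}^\bullet$ and the nilpotent operator $\ml{N}$.

\subsection{Realization of the resonant states by a perverse sheaf}

Let $\ml{P}$ be the category of perverse sheaves on $X$ which are constructible for the given stratification. We identify its objects with regular holonomic $\ml{D}_X$-modules by the Riemann--Hilbert correspondence. The facts that we use about them are collected in appendix~\ref{a:reminder}. Transport along the loop $\theta\mapsto e^{i\theta}$ of $\IC^*$ defines an automorphism $T_F$ of every $F\in\ml{P}$, its \emph{monodromy}.

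\cadre{\begin{theo}\label{t:main}
Suppose that \emph{(W)} holds. There is an object $\ml{J}$ of $\ml{P}$, unique up to isomorphism, such that
\begin{equation}\label{e:universal}
\Hom(F,\ml{J})\simeq H^0(M,F|_M)^*
\end{equation}
functorially in the perverse sheaf $F\in\ml{P}$. Viewing $\ml{J}$ as an algebraic $\ml{D}_X$-module, one has isomorphisms
$$\Gamma(X,\Omega^k_X\otimes\ml{J})\simeq\ml{R}^k,\qquad 0\leq k\leq n,$$
which commute with $d$ and $\iota_V$. The monodromy $T_{\ml{J}}$ is unipotent, and $\ml{N}$ corresponds to $\pm\frac{1}{2i\pi}\log T_{\ml{J}}$.
\end{theo}}

The sign depends only on the convention for the monodromy. By~\eqref{e:universal}, the pair $(\ml{J},T_{\ml{J}})$ is determined by the topology of the stratified pair $(X,M)$ and of the action. For these flows and the trivial bundle, the de Rham theorem of~\cite{DR20c} is recovered by testing $\ml{J}$ against the constant sheaf, see Remark~\ref{r:derham}.

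\begin{coro}\label{c:order}
Let $\ell$ be the least integer such that $(T_{\ml{J}}-1)^\ell=0$. The poles of the Laplace transformed correlation functions have order at most $\ell$. If $M$ is a flag manifold, this order is attained in degree $0$.
\end{coro}

The closest earlier results that we know come from representation theory. On a flag manifold, $\ml{R}^0$ is essentially Casselman's Jacquet module of a degenerate principal series. Jacquet modules were described geometrically by Casian and Collingwood~\cite{CC87} and, as nearby cycles, by Emerton, Nadler and Vilonen~\cite{ENV04}. The link between logarithmic terms and monodromy is present in these works. The contribution of Theorem~\ref{t:main} is the characterization~\eqref{e:universal}, which needs no group, and the identification with the resonant states in all degrees. The main analytic input is Kashiwara's theorem on distribution solutions of regular holonomic systems~\cite{Ka84}.

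\subsection{Holomorphic factorization and intersection cohomology}

In the holomorphic case, let $\ml{P}(Y)$ be the category of perverse sheaves on $Y$ which are constructible for the cells $Y_a$. Denote by $L_a$ the intersection complex of the closure of $Y_a$, by $P_a$ its projective cover, and by $\ID$ the Verdier duality.

\cadre{\begin{theo}\label{t:flag}
In the holomorphic case, one has
$$\Hom(F\boxtimes G,\ml{J})\simeq\Hom(F,\ID G)$$
functorially in $F,G\in\ml{P}(Y)$, and $T_{\ml{J}}$ acts on this space as $T_F^2$.

Suppose moreover that $Y$ is the complete flag manifold of a complex semisimple group, and let $\check Y$ be that of the Langlands dual group. Then, for every $E$,
$$C^0(-E)\simeq\bigoplus_{a,b}\Hom_{H^*(\check Y)}\big(IH^*(\check Y_b),IH^*(\check Y_a)\big)^{\oplus m_{ab}(E)},$$
and $\ml{N}$ corresponds to the product with an ample class of $\check Y$.
\end{theo}}

Here $\check Y_a\subset\check Y$ is the Schubert variety attached to $P_a$ by Soergel's theorem, recalled in paragraph~\ref{a:flag}. Its dimension $d_a$ is the codimension of $Y_a$. The integer $m_{ab}(E)$ is the multiplicity of the eigenvalue $E$ of $V$ in the simple highest weight module $\Gamma(X,L_a\boxtimes L_b)$, and each pair $(a,b)$ occurs for some $E$.

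When $b$ is the sink, $\check Y_b=\check Y$ and the summand is $IH^*(\check Y_a)$. By the hard Lefschetz theorem, for $0\leq 2j\leq d_a$ it consists of
$$\dim IH^{2j}(\check Y_a)-\dim IH^{2j-2}(\check Y_a)$$
Jordan blocks of size $d_a-2j+1$. Thus \textbf{the primitive intersection Betti numbers of Schubert varieties count Jordan blocks of resonances}. In particular, the largest block has size $\dim_\IC Y+1$. The first part of the theorem is a global counterpart of Kashiwara's conjugation functor~\cite{Ka87}.

\subsection{The formula of Frenkel, Losev and Nekrasov}

We remain in the holomorphic case. Let $\ml{F}^p_a$ be the local cohomology of $\Omega_Y^p$ along $Y_a$, that is, the space of holomorphic delta-forms carried by this cell. Write $b\prec a$ if $Y_b$ has complex codimension one in the closure of $Y_a$. The residue along $Y_b$ then defines the Grothendieck--Cousin operator $\delta_{ab}:\ml{F}_a^p\to\ml{F}_b^p$~\cite{Ke78}. The prediction of~\cite{FLN11} is that there is an identification $\ml{R}^\bullet\simeq\bigoplus_a\ml{F}_a^\bullet\otimes\overline{\ml{F}}{}_a^\bullet$ under which
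\begin{equation}\label{e:FLN}
\ml{L}_V=H_0+\sum_{b\prec a}c_{ab}\,\delta_{ab}\otimes\overline{\delta}_{ab}.
\end{equation}
Here $H_0$ is the natural diagonalizable action of $\ml{L}_V$ on each summand, and the $c_{ab}$ are nonzero constants.

\cadre{\begin{theo}\label{t:FLN}
\emph{(1)} Suppose that the closure of $Y_a$ is smooth along $Y_b$ whenever $b\prec a$. Filter $\ml{R}^\bullet$ by the complex dimension of the support. The associated graded space is $\bigoplus_a\ml{F}_a^\bullet\otimes\overline{\ml{F}}{}_a^\bullet$. The operator $\ml{N}$ lowers the filtration by one, and the induced map is $\sum_{b\prec a}c_{ab}\,\delta_{ab}\otimes\overline\delta_{ab}$ with all $c_{ab}\neq0$.

\emph{(2)} Let $Y$ be the Grassmannian of planes in $\IC^4$, with the action of $\operatorname{diag}(1,\tau^7,\tau^{15},\tau^8)$. Then $C^0(-64)$ contains a Jordan block of size at least $3$. In degree $0$, the right-hand side of~\eqref{e:FLN} has no such block for the eigenvalue $64$, whatever the constants $c_{ab}$. Hence~\eqref{e:FLN} is false.
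\end{theo}}

The hypothesis in (1) holds on all flag manifolds, because Schubert varieties are normal. The description of the graded space is already implicit in~\cite{DR20b}. The proof of (2) is an explicit computation which does not depend on Theorem~\ref{t:main}.

\subsection{Conventions}

All coefficients are complex. The symbol $\Gamma$ refers to algebraic sections of a $\ml{D}$-module, whereas $F|_M$ and $H^i(M,F|_M)$ refer to the corresponding perverse sheaf. The module $\ml{O}_X$ corresponds to $\IC_X[n]$. A section or a current is called \emph{finite} if it is annihilated by a nonzero polynomial in $\ml{L}_V$.

\section{Spectral theory of algebraic gradient flows}\label{s:spectral}

\subsection{Normal coordinates}\label{ss:coordinates}

The fixed locus of $\IC^*$ is smooth and defined over $\IR$, so each fixed point $a\in M$ is isolated in $X$. By~\cite{Su74}, it has an invariant affine neighbourhood $U_a$, which we take to be real by intersecting it with its conjugate. The cell $X_a$ is contained in $U_a$. It is closed there, being the fibre over $a$ of the limit map, which is defined on the common zero set of the functions of negative weight.

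Choose real regular functions $x_i,y_j$ on $U_a$ which vanish at $a$, whose differentials form a basis at $a$, and which satisfy
$$Vx_i=\lambda_ix_i,\qquad Vy_j=-\mu_jy_j$$
with positive integers $\lambda_i,\mu_j$. By equivariance, $(x,y)$ is \'etale along $X_a$, the $y_j$ are local equations of $X_a$, and $x:X_a\to\IC^{n_a}$ is an isomorphism. In particular, the flow is analytically linearizable at $a$, and $W^u(a)\simeq\IR^{n_a}$.

Let $\ml{G}_a^k$ be the space of germs of currents at $a$ with basis
\begin{equation}\label{e:monomial}
x^\alpha\,\delta^{(\beta)}(y)\,dx_I\wedge dy_J,\qquad |I|+|J|=k.
\end{equation}
These are eigenvectors of $\ml{L}_V$, with eigenvalue
\begin{equation}\label{e:weight}
\sum_i\alpha_i\lambda_i+\sum_{i\in I}\lambda_i+\sum_j\beta_j\mu_j+\sum_{j\notin J}\mu_j .
\end{equation}

\subsection{The Morse--Smale property}

Embed $M$ equivariantly in a real projective space on which the action is diagonal with weights $m_i$. The linear flow is the gradient flow of $f(u)=\frac12\sum m_iu_i^2/\sum u_i^2$. Since it preserves $M$, the field $V$ is the gradient of $f|_M$, which is a Morse function by the previous paragraph.

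Let $p\in W^u(a)\cap W^s(b)$. By Whitney's condition (a), every limit of $T_{\varphi^t(p)}W^u(a)$ as $t\to+\infty$ contains $T_bW^u(b)$, which is complementary to $T_bW^s(b)$. The intersection is therefore transverse at $\varphi^t(p)$ for large $t$, and hence at $p$.

\subsection{Resonant states}

Let $\Lambda\subset T^*M$ be the union of the conormal bundles of the $W^u(a)$. We use the results of Dang and Rivi\`ere in the following form.

\begin{theo}[\cite{DR19,DR20a,DR21}]\label{t:DR}
A current $u$ of degree $k$ lies in $C^k(z_0)$ if and only if $\WF(u)\subset\Lambda$ and $(\ml{L}_V+z_0)^mu=0$ for some $m$.
\end{theo}

Indeed, these references identify $C^k(z_0)$ with the generalized eigenspace of $-\ml{L}_V$ in an anisotropic Sobolev space. Its order is as negative as we wish near $\Lambda$, and as positive as we wish outside an arbitrarily small conic neighbourhood of $\Lambda$. The eigenspace does not depend on these choices, which gives the condition on the wavefront set. Conversely, a current with $\WF(u)\subset\Lambda$ belongs to all such spaces whose order near $\Lambda$ is negative enough.

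The next lemma is a variant of the local analysis of~\cite{DR20b}.

\begin{lemm}\label{l:local}
Let $u$ be a finite germ of current of degree $k$ at $a$. Suppose that it is supported in $W^u(a)$ and that $\WF(u)$ is conormal to $W^u(a)$. Then $u\in\ml{G}_a^k$.
\end{lemm}

\begin{proof}
Near $a$, the current $u$ is a finite sum of terms $h(x)\delta^{(\beta)}(y)\,dx_I\wedge dy_J$. The wavefront condition shows that each coefficient $h$ is smooth. As the remaining factor is an eigenvector of $\ml{L}_V$, we have $Q(\sum\lambda_ix_i\partial_{x_i})h=0$ for a nonzero polynomial $Q$. A monomial $x^\alpha$ can occur in the Taylor series of $h$ only if $Q(\alpha\cdot\lambda)=0$, so this series is a polynomial $h_0$. The flat function $r=h-h_0$ solves the same equation. Thus $t\mapsto r(e^{-t\lambda}x)$ is an exponential polynomial which decays faster than every exponential, and $r=0$.
\end{proof}

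\section{Resonant states and regular holonomic modules}\label{s:proof}

In this section we prove Theorem~\ref{t:main}. We construct $\ml{J}$ as the module which carries a universal distribution solution, and then show that the values of this solution are exactly the resonant states.

For a stratum $j:S\hookrightarrow X$, set $\Delta_S=j_!\IC[\dim S]$ and $\nabla_S=Rj_*\IC[\dim S]$. We write $\Delta_a,\nabla_a$ when $S=X_a$. Every point of $M$ lies in some $W^u(a)$, so the other strata do not meet $M$. Let $Z_m$ be the union of the strata of dimension at most $m$. It is closed.

\subsection{Distribution solutions}

Let $\Db_M$ be the sheaf of distributions on $M$. For $F\in\ml{P}$, put
$$\ml{S}^i(F)=H^i\big(M,R\ml{H}om_{\ml{D}}(F,\Db_M)\big).$$
These groups vanish for $i<0$ and form long exact sequences. The space $\ml{S}^0(F)$ consists of the $\ml{D}$-linear maps from $F$ to $\Db_M$. By Kashiwara's theorem~\eqref{e:kashiwara} and Verdier duality,
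\begin{equation}\label{e:S}
\ml{S}^i(F)\simeq H^{-i}(M,F|_M)^* .
\end{equation}

\begin{lemm}\label{l:standard}
If $S\cap M=\emptyset$, then $\ml{S}^i(\Delta_S)=0$ for all $i$. For a fixed point $a\in M$, one has $\ml{S}^i(\Delta_a)=0$ for $i\neq0$ and $\dim\ml{S}^0(\Delta_a)=1$. A nonzero element of $\ml{S}^0(\Delta_a)$ has a nonzero germ at each point of $W^u(a)$.
\end{lemm}

\begin{proof}
In the first case $\Delta_S|_M=0$. In the second, $\Delta_a|_M=j'_!\IC[n_a]$, where $j'$ is the inclusion of $W^u(a)\simeq\IR^{n_a}$ in $M$. By~\eqref{e:kashiwara}, the complex of solutions is the dual complex $Rj'_*\IC$, and all the assertions follow.
\end{proof}

\subsection{The universal solution}

\begin{prop}\label{p:J}
There are $\ml{J}\in\ml{P}$ and $\kappa\in\ml{S}^0(\ml{J})$ such that $g\mapsto\kappa\circ g$ is an isomorphism $\Hom(F,\ml{J})\to\ml{S}^0(F)$ for all $F\in\ml{P}$. Let $\ml{J}_m$ be the largest submodule of $\ml{J}$ supported in $Z_m$. Then
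\begin{equation}\label{e:flag}
\ml{J}_m/\ml{J}_{m-1}\simeq\bigoplus_{a:\ n_a=m}\nabla_a ,
\end{equation}
and, if $n_a=m$, the restriction of $\kappa$ to $\ml{J}_m$ has a nonzero germ at each point of $W^u(a)$.
\end{prop}

\begin{proof}
Let $P$ be a projective generator of $\ml{P}$. The functor $\Hom(P,\cdot)$ identifies $\ml{P}$ with the finite dimensional right modules over $\operatorname{End}(P)$. Let $\ml{J}$ correspond to the module $\ml{S}^0(P)$. The left exact functors $\ml{S}^0$ and $\Hom(\cdot,\ml{J})$ agree on projective objects, hence everywhere. We take for $\kappa$ the element corresponding to the identity of $\ml{J}$.

Projective objects are filtered by the $\Delta_S$. By Lemma~\ref{l:standard}, $\ml{S}^i$ vanishes on them for $i>0$. The $\ml{S}^i$ are therefore the derived functors of $\ml{S}^0$:
\begin{equation}\label{e:ext}
\Ext^i(F,\ml{J})\simeq\ml{S}^i(F).
\end{equation}
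In particular $\Ext^1(\Delta_S,\ml{J})=0$ for all $S$. By paragraph~\ref{a:hw} and Lemma~\ref{l:standard}, $\ml{J}$ has a filtration whose quotients are the $\nabla_a$, each occurring once.

By adjunction, $\Ext^1(\nabla_a,\nabla_b)=0$ unless $X_b$ lies in the boundary of $X_a$. So the filtration can be ordered by increasing dimension, and the quotients of equal dimension form a direct sum. Since $\nabla_a$ has no nonzero submodule supported in $Z_{n_a-1}$, this gives~\eqref{e:flag}.

Finally, a nonzero morphism $g:\Delta_a\to\ml{J}$ takes its values in $\ml{J}_{n_a}$. The solution $\kappa\circ g$ is nonzero, so Lemma~\ref{l:standard} gives the last assertion.
\end{proof}

By~\eqref{e:S}, this object satisfies~\eqref{e:universal}. It is unique by Yoneda's lemma.

\subsection{Monodromy}

We recall how the monodromy is read on the side of $\ml{D}$-modules.

\begin{lemm}\label{l:monodromy}
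Let $F\in\ml{P}$. Over an invariant affine open set, every section of $F$ is finite and the eigenvalues of $V$ are integers. The nilpotent part of $V$ defines a nilpotent $\ml{D}_X$-linear endomorphism $\nu_F$. It is functorial in $F$, it vanishes for $F=\nabla_S$, and $T_F=\exp(\pm2i\pi\nu_F)$.
\end{lemm}

\begin{proof}
The module $\nabla_S$ is $\IC^*$-equivariant, so $V$ acts diagonally on its sections, with integer eigenvalues. Every simple object embeds in some $\nabla_S$ and $F$ has finite length, which gives the first assertion. If a differential operator $Q$ satisfies $[V,Q]=wQ$, then $(V-E-w)Q=Q(V-E)$. Hence $\nu_F$ commutes with $Q$. Such operators span the differential operators, so $\nu_F$ is $\ml{D}_X$-linear. It is clearly functorial, and it is nilpotent because it vanishes on simple objects.

Let $\sigma:\IC^*\times X\to X$ be the action. For $s$ in the generalized eigenspace of eigenvalue $E$, send $\sigma^*s$ to $\tau^Es$. This defines a $\ml{D}_X$-linear isomorphism $\sigma^*F\simeq\ml{O}_{\IC^*}\boxtimes F$. Since $\tau\partial_\tau\sigma^*s=\sigma^*(Vs)$, it carries $\tau\partial_\tau$ to $\tau\partial_\tau+\nu_F$. The parallel transport in $\tau$ is thus given by $\tau^{-\nu_F}$.
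\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{ss:proof}

Put $\Gamma^k_m=\Gamma(X,\Omega_X^k\otimes\ml{J}_m)$. The solution $\kappa$ induces a map from $\Gamma_n^k$ to the currents of degree $k$ on $M$, which we still denote by $\kappa$. Being $\ml{D}$-linear, it commutes with $d$, $\iota_V$ and $\ml{L}_V$.

We first check that its values are resonant states. Over an invariant affine open set, $\ml{L}_V$ is diagonalizable on algebraic forms. Finitely many such sets cover $X$. By Lemma~\ref{l:monodromy}, every element of $\Gamma^k_n$ is therefore finite, and the nilpotent part of $\ml{L}_V$ is $1\otimes\nu_{\ml{J}}$.

Now let $p\in W^u(a)$ and let $\eta\in T_p^*M$ be a covector outside $\Lambda$. Its complexification is not conormal to $X_a$, so it is not characteristic for $\ml{J}$. Any section $s$ of $\ml{J}$ near $p$ is thus annihilated by a differential operator whose principal symbol does not vanish at $\eta$. This operator also annihilates $\kappa(s)$, and $\eta\notin\WF(\kappa(s))$ by microlocal ellipticity. By Theorem~\ref{t:DR}, $\kappa$ maps $\Gamma_m^k$ into the space $\ml{R}_m^k$ of resonant states supported in $Z_m$.

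We prove by induction on $m$ that $\kappa:\Gamma_m^k\to\ml{R}_m^k$ is bijective, the case $m=-1$ being trivial. The module $\nabla_a$ is the direct image, from the affine set $U_a$, of the module of delta functions along the closed subvariety $X_a$. Hence $\Omega^k_X\otimes\nabla_a$ has no higher cohomology, and its sections have the formal expressions~\eqref{e:monomial} as a basis. With~\eqref{e:flag}, we get an exact sequence
\begin{equation}\label{e:seq1}
0\to\Gamma^k_{m-1}\to\Gamma^k_m\to\bigoplus_{n_a=m}\Gamma(X,\Omega_X^k\otimes\nabla_a)\to0 .
\end{equation}

If $n_a=m$, then $Z_m$ coincides with $X_a$ near $a$. By Lemma~\ref{l:local}, the germ at $a$ of any $u\in\ml{R}^k_m$ lies in $\ml{G}^k_a$. Suppose that $u$ vanishes on a neighbourhood of $a$. As $u$ is finite, each $\varphi^{t*}u$ is a linear combination of the $\ml{L}_V^ju$, and so vanishes on the same neighbourhood. Hence $u$ vanishes near every point of $W^u(a)$. Taking germs therefore gives an exact sequence
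\begin{equation}\label{e:seq2}
0\to\ml{R}^k_{m-1}\to\ml{R}^k_m\to\bigoplus_{n_a=m}\ml{G}_a^k .
\end{equation}

Near $a$, the module $\ml{J}_m$ equals $\nabla_a$, and it is generated by a section annihilated by the $\partial_{x_i}$ and the $y_j$. The image of this generator under $\kappa$ must be $c\,\delta(y)$ for a constant $c$, and $c\neq0$ by Proposition~\ref{p:J}. So $\kappa$ maps~\eqref{e:seq1} to~\eqref{e:seq2}, and is bijective on the last terms. It is bijective on the first terms by induction, hence also on the middle ones.

The case $m=n$ and Lemma~\ref{l:monodromy} give the theorem.\qed

\begin{proof}[Proof of Corollary~\ref{c:order}]
We have $\nu_{\ml{J}}^\ell=0$, so $\ml{N}^\ell=0$ and~\eqref{e:polar} gives the bound. If $M$ is a flag manifold, so is $X$, and $\Gamma(X,\cdot)$ is faithful on $\ml{D}_X$-modules by paragraph~\ref{a:flag}. Hence $\ml{N}^{\ell-1}\neq0$ on $\ml{R}^0$.
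\end{proof}

\begin{rema}\label{r:derham}
The sheaves $\Omega^k_X\otimes\ml{J}$ have no higher cohomology, so the complex $(\ml{R}^\bullet,d)$ computes $\Ext^\bullet(\ml{O}_X,\ml{J})$. By~\eqref{e:S} and~\eqref{e:ext}, its cohomology in degree $k$ is $H^{n-k}(M)^*\simeq H^k(M)$. Cartan's formula shows that only $z_0=0$ contributes, in agreement with~\cite{DR20c}.
\end{rema}

\section{Holomorphic factorization}

We now prove Theorem~\ref{t:flag}.

\subsection{Restriction to the diagonal}

The restriction of $F\boxtimes G$ to $M$ is $F\otimes G$. By~\eqref{e:universal} and Verdier duality,
$$\Hom(F\boxtimes G,\ml{J})\simeq H^0(Y,F\otimes G)^*\simeq\Hom(F,\ID G).$$
By functoriality, $T_{\ml{J}}$ acts on this space as $T_{F\boxtimes G}$ does. The circle turns the two factors of $X$ in opposite directions, so $T_{F\boxtimes G}=T_F\boxtimes T_G^{-1}$.

On the other hand, $T_F\otimes T_G$ is the monodromy of the complex $F\otimes G$ on $Y$. It acts trivially on $H^0(Y,F\otimes G)$, because the map $(\tau,y)\mapsto(\tau,\tau y)$ trivializes the family of translates of this complex over $\IC^*$. Hence $T_F\otimes T_G^{-1}$ acts as $T_F^2\otimes1$. This proves the first part.

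\subsection{Flag manifolds}

Let $Y$ be a complete flag manifold. For $F\in\ml{P}$, let $\Gamma(X,F)_E$ be the generalized eigenspace of $V$ for the eigenvalue $E$. This functor is exact, by paragraph~\ref{a:flag} and Lemma~\ref{l:monodromy}.

All the fixed points of $X$ are isolated, so formula~\eqref{e:weight} applies to every stratum. It shows that $\Gamma(X,\nabla_S)_E$ is finite dimensional, and the same follows for every object of $\ml{P}$. The functor is therefore represented by a projective object.

By the K\"unneth formula, the projective cover of $L_a\boxtimes L_b$ is $P_a\boxtimes P_b$. Its multiplicity in the representing object is $\dim\Gamma(X,L_a\boxtimes L_b)_E=m_{ab}(E)$. Theorem~\ref{t:main} now gives
$$C^0(-E)\simeq\bigoplus_{a,b}\Hom(P_a\boxtimes P_b,\ml{J})^{\oplus m_{ab}(E)},$$
with $\ml{N}$ acting through $\nu_{\ml{J}}$.

Since $\ID P_b$ is the injective hull of $L_b$, we have $\Hom(F,\ID P_b)\simeq\Hom(P_b,F)^*$ functorially in $F$. By the first part, the summand of index $(a,b)$ is thus $\Hom(P_b,P_a)^*$, and $\ml{N}$ acts on it as the transpose of $2\nu_{P_a}$. A nilpotent matrix is conjugate to its transpose and to its nonzero multiples. Soergel's theorem, in the form given in paragraph~\ref{a:flag}, concludes the proof.\qed

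\section{Grothendieck--Cousin operators}

In this section we prove Theorem~\ref{t:FLN}. We denote by $\nabla_a^Y$ the costandard object of $Y_a$ in $Y$, so that $\nabla_a=\nabla^Y_a\boxtimes\nabla^Y_a$ and $\ml{F}^p_a=\Gamma(Y,\Omega_Y^p\otimes\nabla_a^Y)$.

\subsection{The graded operator}

The strata which meet $M$ have even dimension. By paragraph~\ref{ss:proof}, the filtration by supports is the filtration by the $\ml{R}^\bullet_{2m}$, and its graded space is as stated. By Lemma~\ref{l:monodromy}, $\nu_{\ml{J}}$ maps $\ml{J}_{2m}$ to $\ml{J}_{2m-2}$. It therefore induces morphisms
$$\nu_{ab}:\nabla^Y_a\boxtimes\nabla^Y_a\to\nabla^Y_b\boxtimes\nabla^Y_b,\qquad \dim Y_a=m,\quad\dim Y_b=m-1 .$$
By adjunction, $\Hom(\nabla_a^Y,\nabla_b^Y)$ is dual to $H^1(Y_a\cap B)$, where $B$ is a small ball around $b$. This space vanishes unless $b\prec a$. If $b\prec a$, it is a line by the smoothness hypothesis, and it is spanned by $\delta_{ab}$. The K\"unneth formula gives $\nu_{ab}=c_{ab}\,\delta_{ab}\boxtimes\overline\delta_{ab}$.

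It remains to see that $c_{ab}\neq0$. Choose holomorphic eigencoordinates $(x,w,y)$ at $b$ in which the closure of $Y_a$ is $\{y=0\}$ and $Y_b=\{w=y=0\}$. Over a small invariant affine neighbourhood of $b$ in $X$, the expression $(w\bar w)^{-1}\delta(y)$ is a section of $\nabla_a$ with some eigenvalue $E$. Lift it to a section $s$ of $\ml{J}_{2m}$ in the generalized eigenspace of $E$. By Proposition~\ref{p:J}, after multiplying $s$ by a constant, $u=\kappa(s)$ equals $|w|^{-2}\delta(y)$ near $b$ and outside $Y_b$.

Let $u_0$ be the tensor product of $\delta(y)$ with the Hadamard finite part of $|w|^{-2}$. This finite part is not homogeneous, and
$$(\ml{L}_V-E)u_0=c\,\delta(w)\delta(y)\quad\text{with }c\neq0,\qquad(\ml{L}_V-E)^2u_0=0 .$$
Lemma~\ref{l:local} applies to $u-u_0$ at $b$. As $\ml{L}_V$ is diagonalizable on $\ml{G}_b^0$, we get $(\ml{L}_V-E)(u-u_0)=0$. Hence $\kappa(\nu_{\ml{J}}s)=c\,\delta(w)\delta(y)\neq0$. Since $\ml{J}_{2m-2}=\nabla_b$ near $b$, this shows that $\nu_{ab}\neq0$, and proves (1).

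\subsection{The prediction on the Grassmannian}

We now take $Y$ as in (2). Its cells have dimensions $4,3,2,2,1,0$, and we label them $4,3,2,2',1,0$. We work in degree $0$ and write $\ml{F}_a=\ml{F}_a^0$. The Grothendieck--Cousin operators form the equivariant complex
$$0\to\ml{F}_4\to\ml{F}_3\to\ml{F}_2\oplus\ml{F}_{2'}\to\ml{F}_1\xrightarrow{\ \delta_{10}\ }\ml{F}_0\to0,$$
which computes $H^\bullet(Y,\ml{O}_Y)$~\cite{Ke78}. Since $H^4(Y,\ml{O}_Y)=0$, the map $\delta_{10}$ is onto. Let $K$ be its kernel.

Let $N_0=\sum c_{ab}\,\delta_{ab}\otimes\overline\delta_{ab}$, with arbitrary constants. It commutes with $H_0$, so it is the nilpotent part of the right-hand side of~\eqref{e:FLN}. The compositions $4\to3\to2$, $4\to3\to2'$, $2\to1\to0$ and $2'\to1\to0$ vanish, since we have a complex. The two remaining compositions, from $3$ to $1$, take their values in $K$. Therefore
$$\operatorname{Ran}(N_0^2)\subset K\otimes\overline K .$$

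We compute the holomorphic weights of $K$ with~\eqref{e:weight}.
\begin{itemize}
\item The sink is $\langle e_3,e_4\rangle$, with contracting weights $15,8,8,1$. So every integer $\geq32$ is a weight of $\ml{F}_0$.
\item The fixed point of the one dimensional cell is $\langle e_2,e_3\rangle$, with expanding weight $1$ and contracting weights $7,7,15$. So the weights of $\ml{F}_1$ are $\geq29$, and $29,\dots,35$ have multiplicity one.
\end{itemize}
Being onto, $\delta_{10}$ is injective in the weights $32,\dots,35$. The weights of $K$ thus belong to $\{29,30,31\}\cup[36,\infty)$. No two of them add up to $64$. Hence $N_0^2=0$ on the eigenspace $\{H_0=64\}$.

\subsection{An explicit correlation function}

Parametrize the basin of the sink by the matrices $x\in M_2(\IC)$, the plane being spanned by the columns of $\binom{x}{\mathrm{Id}}$. Then $\varphi^{-t}(x)=A^{1/2}xB^{1/2}$, where
$$A=\operatorname{diag}(A_1,A_2)=\operatorname{diag}(1,e^{-14t}),\qquad B=\operatorname{diag}(B_1,B_2)=\operatorname{diag}(e^{30t},e^{16t}).$$
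We choose
$$\psi_1=\pi^{-4}e^{-\operatorname{Tr}x^*x}\,d\mathrm{vol}(x),\qquad\psi_2=\det(1+x^*x)^{-2}.$$
The form $\psi_1$ extends smoothly by zero to $Y$, since it decays faster than any power of $|x|$ with all its derivatives. The function $\psi_2$ equals $|p_{34}|^4/\|p\|^4$ in Pl\"ucker coordinates, so it is smooth as well. Their correlation function $C(t)$ is the expectation of $\det(1+Bx^*Ax)^{-2}$ for a standard complex Gaussian matrix $x$. We evaluate it for $t>0$ by a classical computation of random matrix theory.

The law of $x^*Ax$ is invariant under unitary conjugation. Its eigenvalues $(r_1,r_2)$ are those of a complex Wishart matrix with covariance $A$. By~\cite{Ja64}, their density on $\IR_+^2$ is
$$\frac{(r_1-r_2)\det\big(e^{-r_k/A_i}\big)_{i,k}}{2A_1A_2(A_1-A_2)} .$$
Write $x^*Ax=U\operatorname{diag}(r_1,r_2)U^*$. Then $\rho=|U_{11}|^2$ is uniform on $[0,1]$, and $\det(1+Bx^*Ax)=\rho P+(1-\rho)Q$ with
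$$P=(1+B_1r_1)(1+B_2r_2),\qquad Q=(1+B_1r_2)(1+B_2r_1).$$
As $P-Q=(B_1-B_2)(r_1-r_2)$, we find
$$\int_0^1\frac{d\rho}{(\rho P+(1-\rho)Q)^2}=\frac1{PQ}=-\frac{\det\big((1+B_jr_k)^{-1}\big)_{j,k}}{(B_1-B_2)(r_1-r_2)} .$$
Expanding the two determinants and integrating in $(r_1,r_2)$ gives
$$C(t)=-\frac{\det\big(g(A_iB_j)\big)_{i,j}}{(A_1-A_2)(B_1-B_2)}=\frac{g(e^{16t})^2-g(e^{30t})\,g(e^{2t})}{e^{30t}(1-e^{-14t})^2},\qquad g(s)=\int_0^\infty\frac{e^{-r}\,dr}{1+sr}.$$

In terms of the exponential integral, $g(s)=s^{-1}e^{1/s}E_1(1/s)$. If $\gamma$ is Euler's constant, it follows that
$$g(s)=\frac{\log s-\gamma}{s}+\frac{\log s+1-\gamma}{s^2}+O\Big(\frac{\log s}{s^3}\Big)\qquad(s\to+\infty).$$
Therefore
$$\boxed{C(t)=196\,t^2e^{-62t}-(30t-\gamma)(2t+1-\gamma)\,e^{-64t}+O(t^2e^{-66t}).}$$
The Laplace transform of $C$ has a pole of order three at $-64$. By~\eqref{e:polar}, $\ml{N}^2\neq0$ on $C^0(-64)$. Together with the previous paragraph, this proves (2).\qed

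\appendix

\section{A reminder on perverse sheaves and $\ml{D}$-modules}\label{a:reminder}

We state here the known results that are used above.

\subsection{The Riemann--Hilbert correspondence}

The de Rham functor identifies regular holonomic algebraic $\ml{D}_X$-modules with perverse sheaves~\cite{HTT08}. The characteristic variety of an object of $\ml{P}$ lies in the union of the conormal bundles of the strata~\cite{KS90}. The complex of holomorphic solutions of $F$ is $\ID F[-n]$.

By Kashiwara's comparison theorem~\cite[\S8]{Ka84}, a regular holonomic module has the same complex of solutions in the distributions on $M$ as in the hyperfunctions on $M$. As $M$ is oriented, the sheaf of hyperfunctions is $i^!\ml{O}_X^{\mathrm{an}}[n]$, where $i:M\hookrightarrow X$. Thus, functorially in $F$,
\begin{equation}\label{e:kashiwara}
R\ml{H}om_{\ml{D}}(F,\Db_M)\simeq i^!\ID F\simeq\ID_M(F|_M).
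\end{equation}

\subsection{Stratifications by affine spaces}\label{a:hw}

By~\cite[\S3.2--3.3]{BGS96}, $\ml{P}$ is a highest weight category with standard objects $\Delta_S$ and costandard objects $\nabla_S$. Its objects have finite length, and its simple objects are the socles of the $\nabla_S$. It has enough projective objects, and each of them has a filtration with quotients of the form $\Delta_S$. The groups $\Ext$ in $\ml{P}$ agree with those of the derived category of sheaves.

In such a category, an object $F$ has a filtration with quotients of the form $\nabla_S$ if and only if $\Ext^1(\Delta_S,F)=0$ for all $S$. The multiplicity of $\nabla_S$ is then $\dim\Hom(\Delta_S,F)$~\cite{Ri91}.

\subsection{Flag manifolds}\label{a:flag}

On a complex flag manifold, the functor of global sections is exact and faithful on $\ml{D}$-modules~\cite{BB81}.

Let $Y$ be a complete flag manifold and let $\mathfrak h$ be the Lie algebra of the maximal torus, so that $\mathfrak h=H^2(\check Y)$. The logarithms of the monodromies of this torus define an action of $H^*(\check Y)$ on the objects of $\ml{P}(Y)$. There is a bijection $a\mapsto\check Y_a$ from the fixed points to the Schubert varieties of $\check Y$ such that
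$$\Hom(P_b,P_a)\simeq\Hom_{H^*(\check Y)}\big(IH^*(\check Y_b),IH^*(\check Y_a)\big)$$
as $H^*(\check Y)$-modules. The regular cocharacter which defines the cells corresponds, up to sign, to an ample class. This is Soergel's theorem~\cite{So90}. Its formulation by monodromy is proved for tilting objects in~\cite{BR18}, and these are exchanged with the projective objects by the Radon transform~\cite{BBM04}.

\end{document}
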